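\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Waiting times for the Gauss curvature flow]{Waiting times for the Gauss curvature flow of general convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constant factors, the time at which the Gauss curvature flow of an arbitrary convex body in $\R^{n+1}$ leaves a given point. In particular, a boundary point stays at rest for a positive time if and only if it is the tip of an inscribed family of ellipsoids whose defining matrices have a positive derivative with determinant bounded away from zero. This characterizes the convex bodies that instantly become smooth and uniformly convex. We also obtain two-sided estimates for the flows by all powers $\alpha>1/2$ of the Gauss curvature.
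\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Motivations}
This paper asks when a point on the boundary of a convex body $K\subset\R^{n+1}$ $(n\geq2)$ starts to move under the flow
\begin{equation}\label{flow}
\p_tX=-\kappa^{\alpha}\nu ,
\end{equation}
where $\kappa$ is the Gauss curvature, $\nu$ is the outer unit normal and $\alpha>0$. The case $\alpha=1$ is the Gauss curvature flow, Firey's model \cite{F} for the wear of stones.

Call a convex body $L$ \emph{regular} if $\p L$ is smooth and has positive curvature. By Tso \cite{T} and Chow \cite{Ch1}, such a body evolves through regular bodies $L_t$ and shrinks to a point in finite time. After that time we set $L_t=\emptyset$. For a general convex body $K$, let $K_t$ be the intersection of the sets $L_t$ over all regular $L$ with $K\subset\inte L$. This is the generalized solution of Andrews \cite{A2}. For $x\in K$, put
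\[
T(x)=T_K(x):=\sup\{t\geq0: x\in K_t\}=\inf_L T_L(x).
\]
When $x\in\p K$, the number $T(x)$ is the \emph{waiting time} of $x$.

For the porous medium equation, the points with positive waiting time are characterized by a growth condition on the initial mass \cite{Al}. For \eqref{flow}, the closest earlier results are the following.

\begin{enumerate}
\item[$\bullet$] Hamilton \cite{H} discovered that flat sides persist under the Gauss curvature flow. Andrews \cite{A2} proved that every convex body instantly becomes regular when $\alpha\leq1/n$, and that flat sides persist when $\alpha>1/n$.

\item[$\bullet$] For $\alpha=1$ and \emph{smooth} $\p K$, Chopp, Evans and Ishii \cite{CEI} showed that $T(x)>0$ if at least two principal curvatures vanish at $x$, and that $T(x)=0$ otherwise.

\item[$\bullet$] For nonsmooth data, Daskalopoulos and Savin \cite[Sections 3 and 4]{DS} showed that $x$ moves instantly if the sections $S_h$ of height $h$ of the initial graph at $x$ satisfy $|S_h|^{2\alpha}h^{1-n\alpha}\to0$ along a sequence $h\to0$. They observed that boundedness is enough if $\alpha>1/2$ and the graph lies above a cylinder with such sections. They also proved that the $(n-1)$-dimensional edges of a cube wait exactly when $\alpha(n-2)>1$.
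\end{enumerate}

To our knowledge, no necessary and sufficient condition for $T(x)>0$ was known for general convex bodies, even for $n=2$ and $\alpha=1$. We give one in all dimensions. We will see that the volumes of the sections do not decide the question.

\subsection{Main results}
Let $B_r$ be the closed ball of radius $r$ centered at the origin. We place the origin so that
\begin{equation}\label{norm}
B_\rho\subset K\subset B_R ,
\end{equation}
and we write $x_s:=(1-s)x$. A \emph{horn} for $(K,x)$ on an interval $I\subset[0,1/2]$ is an absolutely continuous family of symmetric matrices $\Sigma(s)\geq0$, $s\in I$, such that $\Sigma'\geq0$ almost everywhere and
\[
x_s+E(s)\subset K\quad\text{for all }s\in I,\qquad\text{where } E(s):=\Sigma(s)^{1/2}B_1 .
\]
Thus a horn is an increasing family of ellipsoids, placed along the segment from $x$ to the origin and contained in $K$. Define
\[
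\Theta(x):=\sup\Big\{\essinf_{0<s<1/2}\det\Sigma'(s):\ \Sigma\text{ is a horn for $(K,x)$ on }[0,1/2]\Big\}.
\]

\begin{thm}[Waiting times for the Gauss curvature flow]\label{thm1}
Let $\alpha=1$, and let $K\subset\R^{n+1}$ $(n\geq2)$ be a convex body satisfying \eqref{norm}. There is $C=C(n,\rho,R)$ such that
\[
C^{-1}\Theta(x)\leq T(x)\leq C\,\Theta(x)\quad\text{for all }x\in K.
\]
In particular, $x\in\p K$ has a positive waiting time if and only if $(K,x)$ has a horn on $[0,1/2]$ with $\det\Sigma'$ bounded below by a positive constant.
\end{thm}

For example, inside a horizontal flat side one can use a small multiple of $\diag(s^{1/n},\dots,s^{1/n},s^2)$, which recovers the persistence of flat sides. We record two consequences. The first identifies the bodies that the flow regularizes at once.

\begin{cor}[Time of regularization]\label{cor1}
Let $\alpha>0$, $t_*=\sup_{\p K}T$ and $t^*=\sup_KT$. Then $K_t$ is a smooth flow of regular bodies on $(t_*,t^*)$, and on no open interval that meets $(0,t_*)$. When $\alpha=1$, the time $t_*$ is comparable to $\sup_{\p K}\Theta$. In particular, the Gauss curvature flow makes $K$ regular instantly if and only if $\Theta\equiv0$ on $\p K$.
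\end{cor}

The second is an explicit test, in which the number $k$ of flat directions appears as an exponent.

\begin{cor}[An integral test]\label{cor2}
Let $\alpha=1$ and $0\leq k\leq n$. Suppose that, in orthonormal coordinates $(z',z'',z_{n+1})\in\R^k\times\R^{n-k}\times\R$ centered at $x\in\p K$, the body $K$ is given near $x$ by $z_{n+1}\geq g(z'')$. Here $g$ is convex and even, $g(0)=0$, and $g>0$ away from $0$. Assume that the sets $S_s=\{g\leq s\}$ satisfy $S_{\vartheta s}\subset\frac12S_s$ for some $\vartheta\in(0,1)$ and all small $s$. Let $\mu(s)=|S_s|^2s^{1-n}$, with $|S_s|=1$ if $k=n$. Then $T(x)>0$ if and only if
\[
\liminf_{s\to0}\mu(s)>0\quad\text{when }k=0,\qquad\qquad \int_0\mu(s)^{-1/k}\,\frac{ds}{s}<\infty\quad\text{when }k\geq1.
\]
\end{cor}

Here are some examples.
\begin{enumerate}
\item[$\bullet$] Let $g=\sum_{i=1}^{n-k}|z''_i|^{m_i}$ with $m_i\geq1$. Then $x$ waits if and only if either $\sum 1/m_i<(n-1)/2$, or $\sum 1/m_i=(n-1)/2$ and $k=0$.
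\item[$\bullet$] Let $n=2$, $k=1$ and $g=|z''|^2\big|\log|z''|\big|^{-\beta}$ with $\beta>0$. The surface is $C^2$ near $x$, and both principal curvatures vanish at $x$. Nevertheless, $x$ waits if and only if $\beta>1$.
\item[$\bullet$] Let $n=3$. The choices $k=1$, $g=|z''|^2\big|\log|z''|\big|^{-3/4}$ and $k=2$, $g=|z''|\,\big|\log|z''|\big|^{-3/4}$ give sections of comparable volumes. The point waits in the first case and moves instantly in the second.
\end{enumerate}

\medskip
We deduce Theorem \ref{thm1} from an estimate that holds for all $\alpha>1/2$. From now on, except in the proof of Corollary \ref{cor1}, we assume $\alpha>1/2$ and set
\[
\sigma:=2-1/\alpha\in(0,2),\qquad q:=n+\sigma .
\]
Fix $x\in K$. For $s\in[0,1/2]$, consider the rescaled Macbeath regions \cite{M}
\[
N_s:=\Big(\frac{K}{1-s}-x\Big)\cap\Big(x-\frac{K}{1-s}\Big),\qquad\text{so that}\quad(1-s)N_s=\{v:x_s\pm v\in K\}.
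\]
These symmetric convex sets contain $B_{\rho s}$. They increase with $s$ and depend continuously on it. Set $s_0=1/2$. As long as $s_k>0$, let $s_{k+1}$ be the largest $s\in(0,s_k)$ with $N_s\subset\frac12N_{s_k}$, and let $s_{k+1}=0$ if there is no such $s$. The sequence either reaches $0$ or tends to $0$.

For $s\in(s_{k+1},s_k]$, the set $N_s$ meets $\frac12\p N_{s_k}$. By compactness we can therefore fix a vector $e_k$ with
\begin{equation}\label{ek}
e_k\in N_{s_{k+1}},\qquad 2e_k\in\p N_{s_k}.
\end{equation}
In words, $K$ is almost cylindrical in the direction $e_k$ at all scales in $[s_{k+1},s_k]$. Write $[A]_e:=\Cof(A)e\cdot e$, and define
\[
W_k:=\inf_\Sigma\int_{s_{k+1}}^{s_k}[\Sigma'(s)]_{e_k}^{-1/\sigma}\,ds,\qquad \W(x):=\sup_kW_k\in[0,\infty],
\]
where $\Sigma$ ranges over the horns for $(K,x)$ on $[s_{k+1},s_k]$.

\begin{thm}[Waiting times for powers of the Gauss curvature]\label{thm2}
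Let $\alpha>1/2$, and let $K\subset\R^{n+1}$ $(n\geq2)$ be a convex body satisfying \eqref{norm}. There is $C=C(n,\alpha,\rho,R)$ such that, for all $x\in K$ and any choice of the vectors $e_k$,
\[
C^{-1}\big(1+\W(x)\big)^{1-2\alpha}\leq T(x)\leq C\big(1+\W(x)\big)^{1-2\alpha}.
\]
In particular, $T(x)>0$ if and only if $\W(x)<\infty$.
\end{thm}

Together with \cite{A2}, this settles the waiting time question for surfaces in $\R^3$ and all $\alpha>0$. We do not treat the range $1/n<\alpha\leq1/2$, which occurs only for $n\geq3$.

\subsection{On the proofs}
The upper bound for $T$ rests on an idea of Le \cite{Le}. To prove that the Monge--Amp\`ere eigenfunctions of general convex domains are Lipschitz, he used the convex subsolutions
\begin{equation}\label{Le}
x_n^a(|x'|^2+A)-Bx_n,\qquad a>1,
\end{equation}
which modify barriers of Caffarelli \cite{C}, together with the subcritical homogeneity of the equation. The functions \eqref{Le} remain convex along flat parts of the boundary, and they need no information on its shape. Nie \cite{N} has used related barriers to study slopes of solutions at flat boundary pieces.

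We drop the linear term in \eqref{Le} and apply a projective transformation. This gives one convex function for each dyadic scale of an arbitrary convex domain (Lemma \ref{block}). A weighted sum of these functions is a subsolution of $\det D^2U=c|DU|^q$, the principal part of the equation for translating solitons of \eqref{flow} in \cite{U}. The weights solve a recursion that is subcritical precisely because $\alpha>1/2$. Either the weights have a large sum, and we obtain an outer barrier for the flow, or they produce a horn (Proposition \ref{sub}). The second alternative uses a determinant maximization of the kind introduced by Kiefer and Wolfowitz \cite{KW}, together with the maximal inequalities of Hardy--Littlewood and Kolmogorov.

For the lower bound, we average a convex function of the arrival time over the ellipsoids of a horn. This is a deterministic version of the control representation of the Monge--Amp\`ere operator \cite{K1}. The convexity comes from Chow's Harnack inequality. An iteration of De Giorgi type then shows that nothing is lost in passing from the scale $s_k$ to the scale $s_{k+1}$. Iterations of this type were applied to waiting times for thin film equations in \cite{DGG}.

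\medskip
Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n,\alpha,\rho,R$. The support function of a convex set $\Omega$ is $h_\Omega$. Section \ref{mean_sec} contains the mean value inequality. Section \ref{sub_sec} constructs the subsolutions and proves the upper bound in Theorem \ref{thm2}. Section \ref{wait_sec} proves the lower bound, Theorem \ref{thm1} and the corollaries.

\section{A mean value inequality along horns}\label{mean_sec}

Let $A,H\geq0$ be symmetric matrices of size $n+1$, let $e\neq0$, and let $\pi$ be the orthogonal projection onto $e^\perp$. Then
\begin{equation}\label{cof}
[A]_e=\det(A+e\otimes e)-\det A=|e|^2\det\big(\pi A\pi|_{e^\perp}\big).
\end{equation}
In particular, a level set of a function $\phi$ has Gauss curvature $[D^2\phi]_{D\phi}/|D\phi|^{n+2}$. We also have
\begin{equation}\label{amgm}
[A]_e\det H\leq(He\cdot e)\,(\tr AH)^n .
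\end{equation}
For $H=I$, this follows from \eqref{cof}. For $H>0$, apply the case $H=I$ to $H^{1/2}AH^{1/2}$ and $H^{1/2}e$. For singular $H$ it is trivial.

\begin{lem}[Mean value inequality]\label{mean}
Let $V$ be convex on an open convex set $\mathcal O\subset\R^{n+1}$. For $s\in[s_-,s_+]$, let $p_s$ be an affine path with $|p_s'|\leq R$, and let $\Sigma(s)\geq0$ be absolutely continuous with $\Sigma'\geq0$ and $p_s+E(s)\subset\mathcal O$. Let $g\geq0$ be integrable. Suppose that, for almost every $s$,
\[
|DV|^q\leq g(s)^\sigma\big(\tr\Sigma'(s)D^2V\big)^n
\]
at all points where $V$ is twice differentiable. Then
\[
V(p_{s_-})\leq\max_{p_{s_+}+E(s_+)}V+C\int_{s_-}^{s_+}g\,ds .
\]
\end{lem}

\begin{proof}
Let $\beta=n/\sigma$. By Young's inequality, for every $\zeta>0$,
\begin{equation}\label{young}
R|DV|\leq\zeta\tr(\Sigma'(s)D^2V)+C\zeta^{-\beta}g(s)\quad\text{almost everywhere in }\mathcal O.
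\end{equation}
The distributional Hessian of $V$ dominates its pointwise Hessian, so \eqref{young} is preserved by mollification. The union of the ellipsoids is compact in $\mathcal O$. Thus we may assume that $V$ is smooth and, replacing $\Sigma$ by $\Sigma+\e I$, that $\Sigma>0$.

Let $S=\Sigma^{1/2}$, and let $\varpi(y)$ be the probability density on $B_1$ proportional to $(1-|y|^2)^\beta$. Put
\[
F(s)=\int_{B_1}V(p_s+S(s)y)\,\varpi(y)\,dy,\qquad \zeta(y)=\frac{1-|y|^2}{4(\beta+1)} .
\]
We have $y\varpi=-2D(\zeta\varpi)$ and $S'S+SS'=\Sigma'$. An integration by parts and \eqref{young} give
\[
F'(s)=\int_{B_1}\Big(DV\cdot p_s'+\zeta\tr(\Sigma'D^2V)\Big)\varpi\,dy\geq-Cg(s)\int_{B_1}\zeta^{-\beta}\varpi\,dy\geq-Cg(s).
\]
Since $V(p_{s_-})\leq F(s_-)$ by Jensen's inequality, the lemma follows.
\end{proof}

We will apply this lemma to a function of the arrival time. Let $L$ be regular, let $h(\theta,t)$ be the support function of $L_t$, and let $\gamma=1/(1+n\alpha)$. Chow's Harnack inequality \cite{Ch2} (see also \cite{A1}) states that, for every $\alpha>0$ and fixed $\theta$, the function $t^{1-\gamma}(-\p_th)$ is nondecreasing in $t$. Equivalently,
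\begin{equation}\label{harnack}
h(\theta,t)\text{ is a concave function of }t^\gamma .
\end{equation}

\begin{lem}[The arrival time]\label{arrival}
Let $L$ be regular, let $0<\tau<\max T_L$, and let $V=\big(1-(T_L/\tau)^\gamma\big)_+^2$. Then $V$ is convex on $L$ and $0\leq V\leq1$. On $\inte L\cap\{V>0\}$, the function $V$ is smooth and
\begin{equation}\label{Veq}
|DV|^q\leq C\tau^{1/\alpha}V^{\sigma/2}\det D^2V .
\end{equation}
\end{lem}

\begin{proof}
The set $\{(z,t^\gamma):z\in L_t\}$ is convex by \eqref{harnack}. Hence $f=1-(T_L/\tau)^\gamma$ is convex, and so is $V=f_+^2$. On $\{0<T_L<\tau\}$, the function $T_L$ is smooth, its level sets have Gauss curvature $|DT_L|^{-1/\alpha}$, and $|Df|\geq\gamma|DT_L|/\tau$. As $q=n+2-1/\alpha$, we get
\[
[D^2f]_{Df}\geq(\gamma/\tau)^{1/\alpha}|Df|^q .
\]
By \eqref{cof},
\[
\det D^2V=2^{n+1}\det(fD^2f+Df\otimes Df)\geq2^{n+1}f^n[D^2f]_{Df}\geq c\tau^{-1/\alpha}f^{n-q}|DV|^q.
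\]
This is \eqref{Veq}.
\end{proof}

\section{Convex subsolutions and instant motion}\label{sub_sec}

We begin with the projective form of \eqref{Le}. If $v$ is the first term in \eqref{Le}, then $\ell\,v(z/\ell,1/\ell)=\ell^{1-a}(A+|z|^2/\ell^2)$. We adapt the quadratic form and the affine function $\ell$ to a given convex body.

\begin{lem}[Subsolutions at one scale]\label{block}
Let $a>1$, and let $P\subset\R^n$ be a convex body. Set
\[
\|v\|=\max_{y\in P}|y\cdot v|,\qquad G=\frac1{|P|}\int_Py\otimes y\,dy,\qquad \ell(z)=\frac1{|P|}\int_P(2-y\cdot z)\,dy .
\]
Then
\begin{equation}\label{G}
c\|v\|^2\leq Gv\cdot v\leq\|v\|^2\quad\text{for all }v\in\R^n.
\end{equation}
There is $A=A(n,a)>0$ such that
\[
\phi(z):=\ell(z)^{1-a}\Big(A+\frac{Gz\cdot z}{\ell(z)^2}\Big)
\]
is smooth near $P^\circ=\{z:y\cdot z\leq1\text{ for all }y\in P\}$. On $P^\circ$, with $\chi=(1+\|z\|)^{-1}$, it satisfies
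\[
0<\phi\leq C\chi^{a-1},\qquad|D\phi\cdot v|\leq C\chi^a\|v\|,\qquad D^2\phi\geq c\chi^{a+1}G .
\]
Here $c$ and $C$ depend only on $n$ and $a$.
\end{lem}

\begin{proof}
If $|y_0\cdot v|=\|v\|$ with $y_0\in P$, then $|y\cdot v|\geq\|v\|/2$ on $\frac34y_0+\frac14P\subset P$. Thus the mean of $|y\cdot v|$ over $P$ is at least $c\|v\|$, which implies \eqref{G}. For $z\in P^\circ$ and $y\in P$, we have $2-y\cdot z\geq(1+|y\cdot z|)/2$. Hence
\[
c(1+\|z\|)\leq\ell(z)\leq2(1+\|z\|),\qquad Gz\cdot z\leq C\ell(z)^2\qquad\text{on }P^\circ.
\]
Also, $\lambda:=D\ell\cdot v$ satisfies $|\lambda|\leq\|v\|$. The bounds for $\phi$ and $D\phi$ follow. Next,
\begin{align*}
\ell^{a+1}D^2\phi\,v\cdot v&=Aa(a-1)\lambda^2+2Gv\cdot v-4(a+1)\lambda\frac{Gz\cdot v}{\ell}+(a+1)(a+2)\lambda^2\frac{Gz\cdot z}{\ell^2}\\
&\geq Gv\cdot v+\Big(Aa(a-1)-4(a+1)^2\frac{Gz\cdot z}{\ell^2}\Big)\lambda^2 .
\end{align*}
The last bracket is nonnegative if $A$ is large.
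\end{proof}

In the next statement, horns consist of $n\times n$ matrices. The constants do not depend on the diameter of $\Omega$.

\begin{prop}[Subsolutions from the absence of horns]\label{sub}
Let $\Omega\subset\R^n$ be a convex body. Let $x\in\Omega$ with $|x|\leq R$, and let $0<\delta\leq1/2$ be such that $x_\delta+B_{\rho\delta}\subset\Omega$. Suppose that
\[
0<w<\overline W:=\inf\Big\{\int_0^\delta(\det\Sigma')^{-1/\sigma}ds:\ \Sigma\text{ is a horn for $(\Omega,x)$ on }[0,\delta]\Big\}.
\]
Then there is a function $U$, smooth near $\Omega$, with $U(x)=1$ and
\begin{equation}\label{Ueq}
0<U\leq C_0,\qquad D^2U>0,\qquad\det D^2U\geq c\,w^\sigma\big(|DU|+U/\delta\big)^q\qquad\text{on }\Omega,
\end{equation}
where $C_0=C_0(n,\alpha)\geq1$.
\end{prop}

\begin{proof}
For $j\geq0$, let $\delta_j=2^{-j}\delta$ and
\[
P_j=\{y\in\R^n:\ |y|\leq1/\delta_j,\ \ y\cdot(z-x)\leq1\text{ for all }z\in\Omega\}.
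\]
These are increasing convex bodies. Take $a=1+2n/\sigma$, so that $n(a+1)=q(a-1)$. Let $\|\cdot\|_j$, $G_j$ and $\phi_j$ be given by Lemma \ref{block} for $P_j$. Define weights $\omega_j>0$ recursively by
\begin{equation}\label{rec}
\Lambda_j^q=\det Q_j,\qquad\text{where }\Lambda_j:=\frac{\omega_j}{\delta_j},\quad Q_j:=\sum_{i=0}^j\omega_iG_i .
\end{equation}
Put $Q_{-1}=0$. Since $q>n$, the function $\omega\mapsto\omega^{-q}\det(Q_{j-1}+\omega G_j)$ decreases strictly from $\infty$ to $0$, so $\omega_j$ is well defined. The sequence $\Lambda_j$ is increasing. Let $S_J=\sum_{j\leq J}\omega_j$ for $J\leq\infty$.

\medskip
\noindent\textbf{Step 1.} \emph{For each finite $J$, there is $U$ with $U(x)=1$ satisfying \eqref{Ueq} with $S_J$ in place of $w$.}

Let $\widetilde U(z)=\sum_{j\leq J}\omega_j\phi_j(z-x)$. Fix $z\in\Omega$, and put
\[
\chi_j=(1+\|z-x\|_j)^{-1},\qquad M=\max_{j\leq J}\chi_j^{a-1}\Lambda_j .
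\]
The sequence $\chi_j$ is nonincreasing, so $D^2\widetilde U(z)\geq c\chi_j^{a+1}Q_j$ for each $j\leq J$. By \eqref{rec} and the choice of $a$,
\begin{equation}\label{M1}
\det D^2\widetilde U(z)\geq cM^q,\qquad \widetilde U(z)\leq C\sum_{j\leq J}\delta_j\Lambda_j\chi_j^{a-1}\leq C\delta M .
\end{equation}
We claim that also
\begin{equation}\label{M2}
|D\widetilde U(z)|\leq C\sum_{j\leq J}\omega_jr_j\chi_j^a\leq CM,\qquad\text{where }r_j:=\max_{y\in P_j}|y| .
\end{equation}
The first inequality comes from Lemma \ref{block}. For the second, note that there is $j_*\in\{-1,0,\dots,\infty\}$ such that $r_j=1/\delta_j$ for $j\leq j_*$, while $r_j$ equals a constant $r<1/\delta_{j_*+1}$ for $j>j_*$. The terms with $j>j_*$ contribute at most $M\sum_{j>j_*}\delta_jr\leq2M$.

For $1\leq j\leq j_*$, choose a unit vector $v$ with $\|v\|_j=1/\delta_j$. By \eqref{G},
\[
Q_{j-1}v\cdot v\leq\sum_{i<j}\frac{\Lambda_i}{\delta_i}\leq\frac{\Lambda_j}{\delta_j}\leq C\omega_jG_jv\cdot v .
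\]
Thus $Q_j\geq Q_{j-1}$ and $Q_jv\cdot v\geq(1+c)Q_{j-1}v\cdot v$. It follows that $\Lambda_j\geq(1+c)\Lambda_{j-1}$, with a new $c>0$. For $l\geq0$, consider the indices $j\leq\min(j_*,J)$ with $2^{-l-1}<\chi_j\leq2^{-l}$. The sum of their $\Lambda_j$ is at most $C$ times the last one, hence at most $C2^{l(a-1)}M$. These indices therefore contribute at most $C2^{-l}M$ to the sum in \eqref{M2}. Summing over $l$ proves \eqref{M2}.

We have $\widetilde U(x)=2^{1-a}AS_J$, and $\widetilde U\leq C(n,a)S_J$ on $\Omega$. By \eqref{M1} and \eqref{M2}, the function $U=\widetilde U/\widetilde U(x)$ has the required properties.

\medskip
\noindent\textbf{Step 2.} \emph{If $S_\infty<\infty$, there are matrices $A_j>0$ such that}
\begin{equation}\label{Aj}
\tr\Big(G_i\sum_{j\geq i}A_j\Big)\leq1\quad\text{for all }i,\qquad\quad\sum_j\delta_j^{q/\sigma}(\det A_j)^{-1/\sigma}\leq CS_\infty .
\end{equation}

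It suffices to achieve this with all indices in $\{0,\dots,J\}$, for each finite $J$. Indeed, each $A_j$ is then bounded independently of $J$, and a diagonal argument and Fatou's lemma give \eqref{Aj}.

For $\nu\in[0,\infty)^{J+1}$, let $Q_j^\nu=\sum_{i\leq j}\nu_iG_i$. The function
\[
\nu\mapsto q\sum_{j\leq J}\delta_j(\det Q_j^\nu)^{1/q}-\sum_{i\leq J}\nu_i
\]
attains its maximum, because the first sum is homogeneous of degree $n/q<1$. Fix a maximizer $\nu$. Then $\nu_0>0$, since raising $\nu_0$ from $0$ to $\e$ would gain a multiple of $\e^{n/q}$ at the cost $\e$. Hence all $Q_j^\nu$ are invertible. Put
\[
b_j=\delta_j(\det Q_j^\nu)^{1/q},\qquad A_j=b_j(Q_j^\nu)^{-1},\qquad N=\sum_i\nu_i .
\]
The partial derivatives at $\nu$ are nonpositive, which is the first condition in \eqref{Aj}. The radial derivative vanishes, so $n\sum b_j=N$. Moreover, $\delta_j^{q/\sigma}(\det A_j)^{-1/\sigma}=b_j$. It remains to show that $N\leq CS_\infty$.

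Let
\[
m_j=\max_{l\leq j}\frac{\nu_l+\dots+\nu_j}{\omega_l+\dots+\omega_j}.
\]
For any $v$, the sequence $\|v\|_i^2$ is nondecreasing. Summation by parts gives
\[
\sum_{i\leq j}\nu_i\|v\|_i^2\leq m_j\sum_{i\leq j}\omega_i\|v\|_i^2 .
\]
Thus $Q_j^\nu\leq Cm_jQ_j$ by \eqref{G}, and $b_j\leq Cm_j^{n/q}\omega_j$ by \eqref{rec}.

For $\lambda>0$, the set $\{j:m_j>\lambda\}$ is covered by disjoint intervals on each of which $\sum\nu_i>\lambda\sum\omega_i$. To obtain them, start from the largest element of the set and move to the left. Hence $\sum_{m_j>\lambda}\omega_j\leq\min(S_\infty,N/\lambda)$, and
\[
N\leq C\sum_j\omega_jm_j^{n/q}\leq C\int_0^\infty\lambda^{n/q-1}\min(S_\infty,N/\lambda)\,d\lambda\leq CS_\infty^{\sigma/q}N^{n/q}.
\]
Therefore $N\leq CS_\infty$.

\medskip
\noindent\textbf{Step 3.} \emph{We have $\overline W\leq CS_\infty$.}

Assume that $S_\infty<\infty$. Define $\Sigma(0)=0$ and $\Sigma'=\e A_j/\delta_{j+1}$ on $(\delta_{j+1},\delta_j)$. Let $s\in[\delta_{j+1},\delta_j]$. By \eqref{Aj}, $\Sigma(s)\leq\e G_j^{-1}$, so $\|v\|_j\leq C\sqrt\e$ for $v\in E(s)$.

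For a unit vector $\theta$, the function $d(s)=h_\Omega(\theta)-\theta\cdot x_s$ is affine in $s$, with $d(0)\geq0$ and $d(\delta)\geq\rho\delta$. Hence $d(s)\geq\rho s$ and $d(0)\leq d(s)+Rs\leq Cd(s)$. Since $\theta/\max(d(0),\delta_j)\in P_j$, we obtain
\[
\theta\cdot v\leq\max(d(0),\delta_j)\,\|v\|_j\leq C\sqrt\e\,d(s)\quad\text{for }v\in E(s).
\]
So $\Sigma$ is a horn for a small $\e=\e(n,\alpha,\rho,R)$. By \eqref{Aj}, $\int_0^\delta(\det\Sigma')^{-1/\sigma}ds\leq CS_\infty$.

\medskip
Since $w<\overline W$, Step 3 gives a finite $J$ with $CS_J>w$. The proposition now follows from Step 1.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm2}]
Comparison with a ball gives $T\leq C$. So it suffices to fix $k$ and $0<w<W_k$, and to prove that
\begin{equation}\label{upper}
T(x)\leq Cw^{1-2\alpha}.
\end{equation}
Write $s_-=s_{k+1}$, $\delta=s_k$ and $e=e_k$, and let $\pi$ be the orthogonal projection onto $e^\perp$.

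\medskip
\noindent\textbf{Step 1: projecting a cap of $K$.}
By \eqref{ek}, we have $x_s\pm e/2\in K$ for $s\in[s_-,\delta]$. After changing the sign of $e$ if necessary, we also have $x_\delta+le\in\p K$, where $l=2(1-\delta)\in[1,2]$. A supporting hyperplane at this point gives a vector $\xi$ with
\[
\xi\cdot(z-x_\delta)\leq1\ \text{ on }K,\qquad\xi\cdot e=1/l,\qquad|\xi|\leq1/(\rho\delta).
\]
The last bound holds because $x_\delta+B_{\rho\delta}\subset K$. Let
\[
C_1=1+R/\rho,\qquad\psi(z)=\frac{\xi\cdot(z-x)}{4C_1}.
\]
Then $\psi\leq1/4$ on $K$. Also $|\psi|\leq1/4$ on $x_\delta+B_{\rho\delta}$ and at the points $x_s$ with $0\leq s\leq\delta$. With $C_0$ as in Proposition \ref{sub}, set
\[
K'=K\cap\{\psi\geq-C_0\},\qquad\Omega=\pi K'\subset e^\perp .
\]
Then $(\Omega,\pi x,\delta)$ satisfies the geometric hypotheses of that proposition.

Let $\iota:e^\perp\to\xi^\perp$ be the inverse of $\pi|_{\xi^\perp}$. Suppose that $s\in[s_-,\delta]$ and $\pi x_s+v\in\Omega$. Then $x_s+\iota v+\lambda e\in K'$ for some $\lambda$, and evaluating $\psi$ at this point shows that $|\lambda|\leq C$. A convex combination with one of the points $x_s\pm e/2$ gives
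\[
x_s+\frac{\iota v}{1+2|\lambda|}\in K .
\]
Consequently, if $\overline\Sigma$ is a horn for $(\Omega,\pi x)$ on $[0,\delta]$, then $\Sigma=c\,\iota\overline\Sigma\iota^{T}$ is a horn for $(K,x)$ on $[s_-,\delta]$. By \eqref{cof}, $[\Sigma']_e=c^n|e|^2\det\overline\Sigma'$. Hence $W_k\leq C|e|^{-2/\sigma}\overline W$.

Proposition \ref{sub} now provides a function $U$ with $U(\pi x)=1$ and
\begin{equation}\label{Ue}
0<U\leq C_0,\qquad D^2U>0,\qquad|e|^{-2}\det D^2U\geq cw^\sigma(|DU|+U/\delta)^q\qquad\text{on }\Omega .
\end{equation}

\medskip
\noindent\textbf{Step 2: the outer barrier.}
The function $\phi=U\circ\pi+\psi$ is smooth and convex near $K'$, and $D\phi\cdot e=1/(4C_1l)>0$. We have $\phi(x)=1$ and $\phi\leq C_0+1/4$ on $K'$. Also $\phi\leq0$ on $K'\cap\{\psi=-C_0\}$.

On $K'\cap\{\phi\geq1/2\}$ we have $U\geq1/4$, and hence $|D\phi|\leq C(|DU|+U/\delta)$. By \eqref{Ue}, on this set,
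\[
[D^2\phi]_{D\phi}=\frac{(D\phi\cdot e)^2}{|e|^2}\det D^2U\geq cw^\sigma|D\phi|^q .
\]
Choose a regular body $L$ with $K\subset\inte L$, and let $L'=L\cap\{\psi\geq-C_0\}$. If $L$ is close enough to $K$, then $\phi$ is smooth and convex near $L'$, and by continuity
\begin{gather}
\phi\leq C_0+1\ \text{ on }L',\qquad\phi<1\ \text{ on }L'\cap\{\psi=-C_0\},\notag\\
[D^2\phi]_{D\phi}\geq c_1w^\sigma|D\phi|^q\ \text{ on }L'\cap\{\phi\geq1\},\label{bar}
\end{gather}
where $c_1=c_1(n,\alpha,\rho,R)>0$.

Let $\lambda=\frac12(c_1w^\sigma)^\alpha$ and $t_1=(C_0+1)/\lambda$. Suppose that $T_L(x)>t_1$. Maximize $\phi(z)+\lambda t$ over the compact set $\{(z,t):0\leq t\leq t_1,\ z\in L_t\cap L'\}$. The value at $(x,t_1)$ is $C_0+2$. So at a maximum point $(z,t)$ we have $t>0$ and $\phi(z)\geq1$, and hence $\psi(z)>-C_0$.

Since $D\phi\neq0$, the point $z$ lies on $\p L_t$, and $L_t$ touches $\{\phi\leq\phi(z)\}$ from inside at $z$. By \eqref{bar}, the Gauss curvature of $\p L_t$ at $z$ satisfies
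\[
\kappa\geq c_1w^\sigma|D\phi|^{q-n-2}=c_1w^\sigma|D\phi|^{-1/\alpha}.
\]
Following $z$ backward in time along \eqref{flow}, maximality gives $\lambda\geq\kappa^\alpha|D\phi|\geq2\lambda$, a contradiction. Thus $T(x)\leq T_L(x)\leq t_1$. Since $\alpha\sigma=2\alpha-1$, this is \eqref{upper}.
\end{proof}

\section{Positive waiting times and applications}\label{wait_sec}

We will use repeatedly that every horn satisfies $E(s)\subset N_s$, and that $x_s+\frac12N_s\subset K$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm2}]
Assume that $\W=\W(x)<\infty$. Let $L$ be any regular body with $K\subset\inte L$. Each point of $\frac34K$ is the center of a ball of radius $\rho/4$ contained in $K$. Hence $T_L\geq t_0:=\gamma(\rho/4)^{1+n\alpha}$ on $\frac34K$. Let
\[
\tau=\e(1+\W)^{1-2\alpha},
\]
where $\e\in(0,t_0)$ will depend only on $n,\alpha,\rho,R$. Let $V$ be as in Lemma \ref{arrival}. We must show that $V(x)=0$.

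We prove by induction that
\begin{equation}\label{ind}
V=0\quad\text{on }x_{s_k}+\tfrac14N_{s_k}\quad\text{whenever }s_k>0,
\end{equation}
and that $V(x)=0$ if the sequence $(s_k)$ reaches $0$. If it does not, then $x_{s_k}\to x$, and \eqref{ind} gives $V(x)=0$ by continuity. For $k=0$, \eqref{ind} holds because $x_{1/2}+\frac14N_{1/2}\subset\frac14x+\frac12K\subset\frac34K$.

Assume \eqref{ind} for some $k$. Write $s_-=s_{k+1}$, $s_+=s_k$ and $e=e_k$. Choose a horn $\Sigma$ on $[s_-,s_+]$ with
\[
\int_{s_-}^{s_+}[\Sigma']_e^{-1/\sigma}ds\leq1+\W .
\]
Take any $v\in\frac14N_{s_-}$ if $s_->0$, and take $v=0$ if $s_-=0$. In both cases $v\in\frac18N_{s_+}$. The induction step amounts to proving that $V(x_{s_-}+v)=0$.

The symmetric convex sets $Z(s)=E(s)+[-e,e]$ increase with $s$, and $Z(s)\subset2N_s$. For $0\leq r\leq1/16$, define
\[
\Gamma_r=\bigcup_{s_-\leq s\leq s_+}\big(x_s+v+rZ(s)\big),\qquad m(r)=\max_{\Gamma_r}V .
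\]
We have $v+rZ(s)\subset\frac38N_s$, so $\Gamma_r\subset K$. Also $v+rZ(s_+)\subset\frac14N_{s_+}$, so \eqref{ind} gives
\begin{equation}\label{end}
V=0\quad\text{on }x_{s_+}+v+rZ(s_+).
\end{equation}

\medskip
\noindent\textbf{Step 1.} \emph{If $r\geq0$, $\eta>0$ and $r+\eta\leq1/16$, then}
\begin{equation}\label{DG}
m(r)\leq C\e^{1/(2\alpha-1)}\,\eta^{-2(n+1)/\sigma}\,m(r+\eta)^{\frac12+\frac1\sigma}.
\end{equation}

We may assume that $m:=m(r+\eta)>0$. Let $\mathcal O$ be the open convex set of all $z$ such that $z+[-\eta e,\eta e]\subset\inte L\cap\{V<2m\}$. On $\mathcal O$, define
\[
\widetilde V(z)=\max_{|\lambda|\leq\eta}\Big(V(z+\lambda e)-\frac{2m\lambda^2}{\eta^2}\Big).
\]
This function is convex, and $\widetilde V\geq V\geq0$. The maximum is attained only where $|\lambda|<\eta$, because the bracket is negative for $|\lambda|=\eta$.

Let $\widetilde V$ be twice differentiable at $z$, let $\lambda$ be a maximizer, and let $z^*=z+\lambda e$. If $V(z^*)=0$, then $\widetilde V(z)=0$ and so $D\widetilde V(z)=0$. Otherwise $V$ is smooth near $z^*$, and
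\[
D\widetilde V(z)=DV(z^*),\qquad D^2\widetilde V(z)\geq D^2V(z^*),\qquad D^2V(z^*)e\cdot e\leq4m/\eta^2 .
\]
Apply \eqref{Veq} at $z^*$, and then \eqref{amgm} with $H=D^2V(z^*)$ and $A=\eta^2\Sigma'(s)$. In both cases we obtain, for almost every $s$,
\begin{equation}\label{Vtilde}
|D\widetilde V(z)|^q\leq\frac{C\tau^{1/\alpha}m^{1+\sigma/2}}{\eta^{2(n+1)}[\Sigma'(s)]_e}\Big(\tr\eta^2\Sigma'(s)D^2\widetilde V(z)\Big)^n .
\end{equation}

A point of $\Gamma_r$ has the form $x_{s'}+v'$ with $v'\in v+rZ(s')$. Put $p_s=x_s+v'$ for $s\in[s',s_+]$. Then
\[
p_s+\eta E(s)+[-\eta e,\eta e]\subset x_s+v+(r+\eta)Z(s).
\]
Hence $p_s+\eta E(s)\subset\mathcal O$, and $\widetilde V=0$ on $p_{s_+}+\eta E(s_+)$ by \eqref{end}. By \eqref{Vtilde}, Lemma \ref{mean} applies to $\widetilde V$ and $\eta^2\Sigma$. It yields
\[
V(p_{s'})\leq\widetilde V(p_{s'})\leq C\tau^{1/(\alpha\sigma)}\eta^{-2(n+1)/\sigma}m^{\frac12+\frac1\sigma}(1+\W).
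\]
Since $\alpha\sigma=2\alpha-1$, this proves \eqref{DG}.

\medskip
\noindent\textbf{Step 2.} Let $y_i=m(2^{-4-i})$, $\beta=1/\sigma-1/2>0$ and $b=2^{2(n+1)/\sigma}$. By \eqref{DG},
\[
y_0\leq1,\qquad y_{i+1}\leq C\e^{1/(2\alpha-1)}b^{\,i}y_i^{1+\beta}.
\]
Choose $\e$ so small that $C\e^{1/(2\alpha-1)}\leq b^{-1/\beta}$. Then $y_i\leq b^{-i/\beta}$ by induction on $i$. Thus $m(0)=0$, and in particular $V(x_{s_-}+v)=0$.

This completes the induction on $k$. Hence $T_L(x)\geq\tau$ for every $L$, and so $T(x)\geq\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\alpha=\sigma=1$. We will show that
\begin{equation}\label{TW}
\frac{c}{\W(x)}\leq\Theta(x)\leq\frac4{\W(x)},\qquad\Theta(x)\leq C .
\end{equation}
Then $\Theta(x)$ is comparable to $(1+\W(x))^{-1}$, and Theorem \ref{thm2} gives the result.

Let $\Sigma$ be a horn on $[0,1/2]$ with $\det\Sigma'\geq\tau>0$. Since $\tr\Sigma'\geq(n+1)\tau^{1/(n+1)}$ and $\tr\Sigma(1/2)\leq(n+1)R^2$, we have $\tau\leq C$. Fix $k$. By \eqref{ek}, there is $\xi$ with $\xi\cdot e_k=1$ and $|\xi\cdot v|\leq2$ for $v\in N_{s_k}$. For $A>0$, the Cauchy--Schwarz inequality gives
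\[
[A]_{e_k}=(\det A)\,A^{-1}e_k\cdot e_k\geq\frac{\det A}{A\xi\cdot\xi}.
\]
Therefore $W_k\leq\tau^{-1}\Sigma(s_k)\xi\cdot\xi\leq4/\tau$. This proves both upper bounds in \eqref{TW}.

Conversely, let $\W(x)<w<\infty$. For each $k$, choose a horn $\Sigma_k$ on $[s_{k+1},s_k]$ with $\int[\Sigma_k']_{e_k}^{-1}ds\leq w$. Define $\Sigma(0)=0$ and
\[
\Sigma'=\Sigma_k'+\frac{e_k\otimes e_k}{w[\Sigma_k']_{e_k}}\quad\text{on }(s_{k+1},s_k).
\]
By \eqref{cof}, $\det\Sigma'\geq1/w$. For $s\in[s_{k+1},s_k]$,
\[
\Sigma(s)\leq\Sigma_k(s)+e_k\otimes e_k+\sum_{i>k,\ s_i>0}\big(\Sigma_i(s_i)+e_i\otimes e_i\big).
\]
The ellipsoid of a sum of matrices lies in the Minkowski sum of their ellipsoids. Moreover, $N_{s_i}\subset2^{k+1-i}N_s$ for the indices $i$ in this sum. Hence $\Sigma(s)^{1/2}B_1\subset6N_s$, and $\Sigma/144$ is a horn. Thus $\Theta(x)\geq144^{-n-1}/w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
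If $x\in\p K$ and $\theta$ is an outer normal to $K$ at $x$, then $h_{K_t}(\theta)$ is constant for $0\leq t\leq T(x)$. Along a smooth flow of regular bodies it would be strictly decreasing. This proves the assertion about $(0,t_*)$.

Smoothness after $t_*$ follows from a standard argument (compare \cite{A2}), which we include. Let $t_*<t_1<t_2<t^*$. Let $L^i$ be regular bodies that contain $K$ in their interiors and decrease to $K$, and let $h^i(\cdot,t)$ be the support function of $L^i_t$. Since $K_{t_1}\subset\inte K$, the difference $h^i(\cdot,0)-h^i(\cdot,t_1)$ has a positive lower bound for all large $i$. Also, $h^i$ is uniformly bounded on $[0,t^*]$. By \eqref{harnack}, the speed $S=-\p_th^i$ therefore satisfies $c\leq S\leq C$ on $[t_1,t_2]$. In this proof, the constants may depend on $K,t_1,t_2$, but not on $i$.

Let $r=\nabla^2h^i+h^iI$ on the sphere, so that $S=(\det r)^{-\alpha}$ and $\p_tr=-\nabla^2S-SI$. Consider a point where the largest eigenvalue of $r$ attains its spatial maximum $\lambda(t)$, and diagonalize $r$ there with $r_{11}=\lambda$. At this point,
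\[
\nabla_1\nabla_1r_{ll}=\nabla_l\nabla_lr_{11}+r_{ll}-r_{11}\leq r_{ll}-r_{11}.
\]
Since $(\det r)^{-\alpha}$ is a convex function of $r$, we obtain, for almost every $t$,
\[
\lambda'\leq\alpha S\big(n-\lambda\tr r^{-1}\big)\leq C-c\lambda^{n/(n-1)} .
\]
Here we used $\tr r^{-1}\geq(\lambda/\det r)^{1/(n-1)}$. Thus $r$ is bounded above, and hence below, on compact subintervals of $(t_1,t_2]$, uniformly in $i$.

The equation $\p_th=-(\det r)^{-\alpha}$ is then uniformly parabolic and concave. Krylov's interior $C^{2,\beta}$ estimate \cite{K2} and the Schauder estimates give uniform bounds on all derivatives, and we let $i\to\infty$. The statements for $\alpha=1$ follow from Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here the constants may depend on $K$ and $x$. Let $\Pi_s=\{|v'|\leq1\}\times S_s\times[-s,s]$. We first check that
\begin{equation}\label{box}
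c\,\Pi_s\subset N_s\subset C\,\Pi_s\quad\text{for small }s.
\end{equation}
If $x_s\pm v\in K$ and $|v|$ is small, then $|v_{n+1}|\leq Cs$ and $g(v'')\leq Cs$, because $g$ is nonnegative, even and convex. Conversely, let $v=(v',v'',0)$ with $|v'|$ small and $g(v'')\leq2\rho s$, and let $\mathbf n$ be the last coordinate vector. The points $x_{2s}-2\rho s\mathbf n$ and $x\pm v+2\rho s\mathbf n$ lie in $K$, hence so do their midpoints $x_s\pm v/2$. Since $B_{\rho s}\subset N_s$, and $S_{\lambda s}\subset\lambda S_s$ for $\lambda\geq1$, we obtain \eqref{box}. The last inclusion also shows that $\mu(s)$ is comparable to $\mu_j:=\mu(2^{-j})$ for $s\in[2^{-j-1},2^{-j}]$.

Suppose that $T(x)>0$. By Theorem \ref{thm1}, there is a horn with $\det\Sigma'\geq c$. Let $\Delta_j=\Sigma(2^{-j})-\Sigma(2^{-j-1})$, and let $\e_j$ be the trace of its $z'$-block. Then $\sum\e_j<\infty$. The determinant inequalities of Minkowski and Fischer, together with \eqref{box}, give
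\[
c\,2^{-j(n+1)}\leq\det\Delta_j\leq C\e_j^k\,|S_{2^{-j}}|^2\,4^{-j},
\]
where the factor $\e_j^k$ is absent if $k=0$. Thus $\mu_j\geq c$ if $k=0$, and $\sum\mu_j^{-1/k}\leq C\sum\e_j<\infty$ if $k\geq1$.

Conversely, assume the condition in the corollary. Let $H_j^{1/2}B_1$ be the John ellipsoid of $S_{2^{-j}}$. Fix a large $j_0$. Define $\Sigma(0)=0$ and
\[
\Sigma'=\e\,2^j\diag\big(\mu_j^{-1/k}I_k,\ H_j,\ 4^{-j}\big)\quad\text{on }(2^{-j-1},2^{-j}),\quad j\geq j_0,
\]
omitting the first block if $k=0$. Set $\Sigma'=\e I$ on $(2^{-j_0},1/2)$. Then $\det\Sigma'$ is bounded below by a positive constant. The hypothesis $S_{\vartheta s}\subset\frac12S_s$ implies $\sum_{i\geq j}H_i\leq CH_j$. Hence $E(s)\subset C\sqrt\e\,\Pi_s$ for $s\leq2^{-j_0}$. By \eqref{box}, $\Sigma$ is a horn when $\e$ is small. Theorem \ref{thm1} gives $T(x)>0$.
\end{proof}

\end{document}
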